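\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bk}{\mathbf k}

\begin{document}

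\title[The Glover--Homer Conjectures]{Cohomology Homomorphisms of Partial Flag Manifolds and the Glover--Homer Conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all graded homomorphisms between the cohomology rings of two partial flag manifolds of $\C^N$, over any field of characteristic zero. This proves the conjectures of Glover--Homer and Hoffman--Homer on endomorphisms and automorphisms, and extends Lin's recent solution of Hoffman's conjecture from Grassmannians to all partial flag manifolds. As an application, we prove the Glover--Homer conjecture on the fixed point property (FPP) of real, complex and quaternionic flag manifolds. We also show that products of flag manifolds with the FPP have the FPP. Together with Lin's results outside type $A$, this decides the FPP for every flag manifold of a real semisimple Lie group.
\end{abstract}

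\maketitle

\section{Introduction}

A space has the \emph{fixed point property (FPP)} if none of its continuous self-maps is free of fixed points. Let $\F$ be $\R$, $\C$ or $\mathbb H$, and let $\bn=(n_1,\dots,n_r)$ be a sequence of $r\ge2$ positive integers with sum $|\bn|=N$. The partial flag manifold $\Fl_\F(\bn)$ consists of the orthogonal decompositions $\F^N=V_1\oplus\dots\oplus V_r$ with $\dim V_b=n_b$. We also write $V_b$ for the tautological bundles. In 1982 Glover and Homer extended O'Neill's conjecture for Grassmannians \cite{ONe74} as follows.

\begin{conjecture}[\cite{GH82}]\label{conj:FPP}
$\Fl_\F(\bn)$ has the FPP if and only if the $n_b$ are distinct and, when $\F=\R$ or $\C$, at most one of them is odd.
\end{conjecture}

They proved that the condition is necessary. Its sufficiency leads, through the Lefschetz theorem, to the endomorphisms of the ring
\[
A_K(\bn)=H^{2*}(\Fl_\C(\bn);K),
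\]
which we grade by half the cohomological degree. The \emph{Adams map} with parameter $t\in K$ multiplies degree $j$ by $t^j$. A homomorphism is \emph{trivial} if it vanishes in positive degrees. It is \emph{projective} if its image lies in the subalgebra generated by $c_1(V_b)$ for some $b$ with $n_b=1$.

\begin{conjecture}[\cite{GH81,HH84}; see also \cite{MR22}]\label{conj:ring}
Every graded endomorphism of $A_\Q(\bn)$ is either projective or an Adams map composed with a permutation of tautological bundles of equal rank. Every graded automorphism is of the second kind.
\end{conjecture}

For Grassmannians, Hoffman \cite{Hof84a} classified the rational endomorphisms that are nonzero on $c_1$. Lin \cite{Lin26} recently proved that all others are trivial, and deduced Conjecture~\ref{conj:FPP} for $r=2$. His main theorem says that this vanishing holds over a field $K$ for all Grassmannians simultaneously exactly when $K$ has characteristic zero and $-1\notin K^2$. For $r\ge3$ the conjectures were known for special families of $\bn$; see \cite{GH81,GH82,HH84,MR22}, and \cite{Hof84b} for complete flags. In related recent work, Duan, Huang and Zhao \cite{DHZ26} treat self-maps of generalized Grassmannians that are nonzero on $H^2$, and Mandal \cite{Man26} treats maps of nonzero degree between different flag manifolds.

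Our main result classifies the homomorphisms between any two flag manifolds of $\C^N$. Let $\bm=(m_1,\dots,m_s)$ be a second sequence, with $s\ge2$ and tautological bundles $U_1,\dots,U_s$.

\begin{mainthm}\label{thm:hom}
Let $K$ be a field of characteristic zero and let $|\bm|\le|\bn|=N$. If $|\bm|<N$, every graded $K$-algebra homomorphism $\varphi:A_K(\bm)\to A_K(\bn)$ is trivial. If $|\bm|=N$, the nontrivial ones are exactly the following.
\begin{enumerate}
\item[(I)] For $t\in K^\times$ and a map $\pi:\{1,\dots,r\}\to\{1,\dots,s\}$ with $m_a=\sum_{\pi(b)=a}n_b$ for all $a$,
\[
\varphi(c_j(U_a))=t^jc_j\Big(\bigoplus_{\pi(b)=a}V_b\Big).
\]
\item[(II)] For an index $b$ with $n_b=1$ and a factorization
\[
1-\lambda z^N=\prod_{a=1}^s(1+\gamma_{a,1}z+\dots+\gamma_{a,m_a}z^{m_a})
\]
in $K[z]$ with $\lambda\ne0$, one has $\varphi(c_j(U_a))=\gamma_{a,j}\,c_1(V_b)^j$.
\item[(III)] For $\bm=(2,2)$, a rank two sum $V$ of some of the $V_b$, and $\alpha,\beta\in K^\times$ with $\alpha^2+\beta^2=0$,
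\[
\varphi(c_1(U_a))=0,\qquad \varphi(c_2(U_1))=-\varphi(c_2(U_2))=\alpha c_2(V)+\beta c_2(V^\perp).
\]
\end{enumerate}
\end{mainthm}

Type (III) is essentially Lin's example on $\Gr(2,\C^4)$. Thus the condition $-1\notin K^2$ in his theorem is caused by this one Grassmannian. His examples in positive characteristic show that our hypothesis on $K$ cannot be dropped.

\begin{corollary}\label{cor:ring}
Let $K$ be a field of characteristic zero. Conjecture~\ref{conj:ring} holds with $K$ in place of $\Q$, except that the assertion on endomorphisms fails when $\bn=(2,2)$ and $-1\in K^2$. For every complex Grassmannian other than $\Gr(2,\C^4)$, a graded endomorphism over $K$ that annihilates $c_1$ is trivial.
\end{corollary}

\begin{mainthm}\label{thm:FPP}
Conjecture~\ref{conj:FPP} is true. Moreover, when $\Fl_\F(\bn)$ has the FPP, every self-map of it has nonzero Lefschetz number.
\end{mainthm}

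The proof of Theorem~\ref{thm:hom} starts from two ideas of \cite{Lin26}: deform the relation of top degree, and use complex conjugation on the unit fiber of the deformation. In our setting that fiber is the set of orderings of the $N$-th roots of unity, and a homomorphism gives a family of $\{0,1\}$-valued functions on it. Using the descent basis of Garsia and Stanton, we show that these functions are multi-affine polynomials. The key step is an application of Ptolemy's theorem, which shows that for $N\ne4$ such a function is a sum of functions of one variable. A theorem of Ellis, Friedgut and Pilpel then leaves only (I) and (II). We do not use the classification results of Hoffman or Lin in this proof.

A product of closed manifolds with the FPP need not have the FPP \cite{Hus77}. Lin asks whether this can happen for flag manifolds or homogeneous spaces \cite[Question~1.8]{Lin26}. For flag manifolds it cannot, and this completes their classification. As in \cite{Lin26}, a parabolic subgroup means the normalizer of a parabolic subalgebra.

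\begin{mainthm}\label{thm:all}
Let $G$ be a connected real semisimple Lie group and $P$ a proper parabolic subgroup. Write $G/P$ as a product of positive-dimensional flag manifolds of simple groups. Then $G/P$ has the FPP if and only if each factor is one of the following:
\begin{enumerate}
\item $\Fl_\R(\bn)$ or $\Fl_\C(\bn)$, with the $n_b$ distinct and at most one of them odd;
\item $\Fl_{\mathbb H}(\bn)$, with the $n_b$ distinct;
\item $\mathbb OP^2$, the complex variety $E_6/P_1$, or the quotient of $\Gr(2,\mathbb H^4)$ by $V\mapsto V^\perp$.
\end{enumerate}
In particular, a product of flag manifolds with the FPP has the FPP.
\end{mainthm}

For the simple factors that do not come from $\mathfrak{sl}(N,\F)$ we rely on \cite[Theorems~2 and~3]{Lin26}, where the spaces in (3) and their products among themselves are treated. Our product argument also gives the following.

\begin{corollary}\label{cor:homog}
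If two simply connected homogeneous spaces of compact Lie groups have the FPP, then so does their product.
\end{corollary}

We do not settle Lin's question for arbitrary homogeneous spaces, and we do not classify cohomology endomorphisms outside type $A$.

\subsection*{Organization of this paper}
Section~\ref{sec:pre} converts homomorphisms into functions on the unit fiber, and Section~\ref{sec:dual} shows that these functions are multi-affine. Section~\ref{sec:proof} proves Theorem~\ref{thm:hom} and Corollary~\ref{cor:ring}. Section~\ref{sec:FPP} proves the results on the FPP.

\section{Preliminaries}\label{sec:pre}

\subsection{Borel's presentation}
Put $[N]=\{1,\dots,N\}$ and $x_I=\prod_{i\in I}x_i$ for $I\subset[N]$. Let $e_j$ be the elementary symmetric polynomials in $x_1,\dots,x_N$, and let
\[
R_K=K[x_1,\dots,x_N]/(e_1,\dots,e_N).
\]
Divide $[N]$ into blocks $I_1,\dots,I_r$ of sizes $n_1,\dots,n_r$, and let $\mathfrak S_\bn\subset\mathfrak S_N$ be the subgroup preserving each block. By Borel \cite{Bor53}, $A_K(\bn)$ is generated by the Chern classes of the $V_b$, subject only to $\prod_bc(V_b)=1$. In characteristic zero it is identified with $R_K^{\mathfrak S_\bn}$ by $c(V_b)=\prod_{i\in I_b}(1+x_i)$.

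It therefore suffices to study graded homomorphisms $\varphi:A_K(\bm)\to R_K$. Such a homomorphism is encoded by the monic polynomials
\[
Q_a(u)=\sum_{j=0}^{m_a}(-1)^j\varphi(c_j(U_a))\,u^{m_a-j},\qquad 1\le a\le s,
\]
whose only constraint is $\prod_aQ_a(u)=u^{|\bm|}$ in $R_K[u]$. Until the proof of Theorem~\ref{thm:hom} we take $K=\C$ and omit it from the notation. We write $R_j$ for the degree $j$ part of $R$.

\subsection{The deformation and its unit fiber}
Set
\[
B=\C[x_1,\dots,x_N]/(e_1,\dots,e_{N-1}),\qquad q=(-1)^{N-1}e_N .
\]
Then $R=B/(q)$ and $\prod_i(u-x_i)=u^N-q$ in $B[u]$. For a Grassmannian, the invariant subring of $B$ is the small quantum cohomology used in \cite{Lin26}. Let $\mu_N$ be the group of $N$-th roots of unity and $\zeta=e^{2\pi\sqrt{-1}/N}$. The points of the fiber $q=1$ form the set
\[
Z=\{x\in\C^N:\{x_1,\dots,x_N\}=\mu_N\},\qquad |Z|=N!.
\]

\begin{lemma}\label{lem:fiber}
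Homogeneous polynomials whose classes form a basis of $R$ also form a $\C[q]$-basis of $B$, and their restrictions form a basis of the functions on $Z$. Restriction to $Z$ is injective on each $B_j$, and $B$ is reduced.
\end{lemma}

\begin{proof}
The given polynomials form a basis of $\C[x]$ over $\C[e_1,\dots,e_N]$, and there are $N!$ of them. This gives the first claim. Since every $e_j$ is constant on $Z$, their restrictions span the $N!$-dimensional space of functions on $Z$, so they are a basis. A homogeneous element $\sum_vc_vq^{k_v}v$ of $B$, with $v$ running through the basis, restricts to $\sum_vc_vv$. This gives injectivity. Hence $B$ has no nonzero homogeneous nilpotent element, and it is reduced.
\end{proof}

For $j<N$ we have $R_j=B_j$, so we may and do regard elements of $R_j$ as functions on $Z$. This applies to the coefficients of the $Q_a$ when $|\bm|\le N$, because $s\ge2$. The next statement is the analogue of \cite[Proposition~2.5]{Lin26}.

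\begin{proposition}\label{prop:normal}
Let $\varphi:A(\bm)\to R$ be a nontrivial graded homomorphism with $|\bm|\le N$. Then $|\bm|=N$, and after composing $\varphi$ with an invertible Adams map we have $\prod_aQ_a(u)=u^N-1$ at every point of $Z$.
\end{proposition}

\begin{proof}
The kernel of $B\to R$ is zero in degrees below $N$ and is $\C q$ in degree $N$. So in $B[u]$ we have $\prod_aQ_a(u)=u^{|\bm|}-\lambda q$ for some $\lambda\in\C$, with $\lambda=0$ if $|\bm|<N$. If $\lambda=0$, then $Q_a(u)=u^{m_a}$ at every point of $Z$, and $\varphi$ is trivial by Lemma~\ref{lem:fiber}. Hence $\lambda\neq0$. Now compose with the Adams map with parameter $t$, where $t^N\lambda=1$.
\end{proof}

We call such a $\varphi$ \emph{normalized}. For $x\in Z$ let $T_a(x)$ be the set of roots of $Q_a$ at $x$. Then
\[
\mu_N=T_1(x)\sqcup\dots\sqcup T_s(x),\qquad |T_a(x)|=m_a .
\]
By homogeneity, $T_a(\omega x)=\omega T_a(x)$ for $\omega\in\mu_N$. By Newton's identities, the power sums
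\[
F_{a,j}(x)=\sum_{\eta\in T_a(x)}\eta^j,\qquad 1\le j\le N-1,
\]
belong to $R_j$. Define $g_a:Z\to\{0,1\}$ by $g_a(x)=1$ if and only if $1\in T_a(x)$. Then $\sum_ag_a=1$ and
\begin{equation}\label{eq:g}
g_a=\frac1N\Big(m_a+\sum_{j=1}^{N-1}F_{a,j}\Big),\qquad
T_a(x)=\{\omega\in\mu_N:g_a(\omega^{-1}x)=1\}.
\end{equation}

\section{Curious Duality and Squarefree Support}\label{sec:dual}

On the unit fiber of a Grassmannian, complex conjugation is the curious duality of Postnikov and Hengelbrock \cite{Pos05,Hen02}. Lin uses it to confine the images of the Chern classes to hook Schur polynomials \cite[Proposition~4.1]{Lin26}. We obtain a version for all flag manifolds by replacing the Schur basis with the descent basis.

For $w\in\mathfrak S_N$ put $\Des(w)=\{d:w(d)>w(d+1)\}$, $\des(w)=|\Des(w)|$ and $\maj(w)=\sum_{d\in\Des(w)}d$.

\begin{theorem}[\cite{Gar80,GS84}]\label{thm:GS}
The monomials $v_w=\prod_{d\in\Des(w)}x_{w(1)}\cdots x_{w(d)}$, for $w\in\mathfrak S_N$, form a basis of $R$.
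\end{theorem}

A polynomial is \emph{multi-affine} if it is a linear combination of squarefree monomials.

\begin{proposition}\label{prop:squarefree}
Let $0<j<N$, $F\in R_j$ and $F'\in R_{N-j}$. If $\overline{F(x)}=F'(x)$ for all $x\in Z$, then $F$ is represented by a multi-affine polynomial of degree $j$.
\end{proposition}

\begin{proof}
On $Z$ we have $\overline{x_I}=x_I^{-1}=(-1)^{N-1}x_{[N]\setminus I}$. Hence $\overline{v_w}=\pm v_w'$ on $Z$, where
\[
v'_w=\prod_{d\in\Des(w)}x_{w(d+1)}\cdots x_{w(N)},\qquad \deg v_w'=N\des(w)-\maj(w).
\]
Let $w_0(i)=N+1-i$. The descents of $w_0ww_0$ are the numbers $N-d$ with $d\in\Des(w)$, so $v_w'$ is obtained from $v_{w_0ww_0}$ by the substitution $x_i\mapsto x_{w_0(i)}$. The $v_w'$ therefore form another homogeneous basis of $R$. By Lemma~\ref{lem:fiber} they are linearly independent on $Z$.

Write $F=\sum_{\maj(w)=j}c_wv_w$. Then $F'=\sum\pm\overline{c_w}\,v_w'$ on $Z$. On the other hand, $F'$ is a combination of those $v'_w$ that have degree $N-j$. So $c_w\ne0$ implies $N\des(w)-j=N-j$. This means $\des(w)=1$, and then $v_w$ is squarefree.
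\end{proof}

\begin{corollary}\label{cor:multi}
If $\varphi$ is normalized, each $g_a$ is the restriction to $Z$ of a multi-affine polynomial.
\end{corollary}

\begin{proof}
Since $T_a(x)\subset\mu_N$, we have $\overline{F_{a,j}}=F_{a,N-j}$ on $Z$. Apply Proposition~\ref{prop:squarefree} and \eqref{eq:g}.
\end{proof}

\section{Proof of Theorem~\ref{thm:hom}}\label{sec:proof}

\subsection{Boolean functions on the unit fiber}
Call a function on $Z$ \emph{additive} if it has the form $\sum_i\phi_i(x_i)$ with $\phi_i:\mu_N\to\C$. Let $\sigma_{ij}$ exchange $x_i$ and $x_j$. For a multi-affine polynomial $g$ and four distinct indices $i,j,k,l$, we have
\begin{equation}\label{eq:dd}
(1-\sigma_{ij})(1-\sigma_{kl})g=(x_i-x_j)(x_k-x_l)\,\partial_{ij}\partial_{kl}g,
\end{equation}
where $\partial_{ij}\partial_{kl}g$ is a multi-affine polynomial \emph{in the remaining $N-4$ variables}.

\begin{lemma}\label{lem:additive}
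If $g$ is multi-affine and all the polynomials $\partial_{ij}\partial_{kl}g$ vanish, then $g|_Z$ is additive.
\end{lemma}

\begin{proof}
We may assume that $g=\sum_{|I|=d}f(I)x_I$ is homogeneous. The cases $d=0$ and $d=N$ give constants. On $Z$ we have $\prod_{l\ne i}(1+x_lz)=(1-(-z)^N)/(1+x_iz)$, so
\begin{equation}\label{eq:omit}
\sum_{|I|=d,\ i\notin I}x_I=(-x_i)^d\qquad(0\le d<N).
\end{equation}
This settles $d=N-1$.

Let $1\le d\le N-2$. For $i\ne j$ and a $(d-1)$-subset $M$ avoiding $i,j$, consider $f(M\cup i)-f(M\cup j)$. The equation $\partial_{ij}\partial_{kl}g=0$ says that this difference is unchanged when an element $k$ of $M$ is replaced by $l$. So it is a number $\delta_{ij}$ independent of $M$. Choosing $M$ to avoid three given indices yields $\delta_{ij}+\delta_{jk}=\delta_{ik}$. Thus $\delta_{ij}=a_i-a_j$ for suitable $a_i$, and $f(I)-\sum_{i\in I}a_i$ is constant. Since $e_d=0$ on $Z$, formula \eqref{eq:omit} gives $g=-\sum_ia_i(-x_i)^d$ on $Z$.
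\end{proof}

An \emph{arc} of length $n$ is a set $\{\zeta^{c+1},\dots,\zeta^{c+n}\}$.

\begin{lemma}\label{lem:arc}
Let $0\le n<N$. A multi-affine polynomial in $n$ variables that vanishes at every ordering of every arc of length $n$ is zero.
\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $n\ge1$ write the polynomial as $G_0+y_nG_1$, with $G_0,G_1$ multi-affine in $y_1,\dots,y_{n-1}$. Each arc of length $n-1$ can be completed to an arc of length $n$ by at least two different roots of unity. So $G_0$ and $G_1$ vanish at each of its orderings, and they are zero by induction.
\end{proof}

\begin{proposition}\label{prop:boolean}
Let $N\ne4$. If $g$ is multi-affine and $g(Z)\subset\{0,1\}$, then $g|_Z$ is additive.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:additive} and symmetry, we may assume $N\ge5$ and need only show that $G=\partial_{12}\partial_{34}g$ is zero. Let $y=(x_5,\dots,x_N)$ be an ordering of an arc of length $N-4$, and suppose that $G(y)\ne0$.

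The four unused roots of unity are consecutive, and we can assign them to $x_1,\dots,x_4$ in any order without changing $G(y)$. Put $d_j=|1-\zeta^j|=2\sin(j\pi/N)$. The three ways of pairing the four roots give $|(x_1-x_2)(x_3-x_4)|$ the values $d_1^2$, $d_1d_3$ and $d_2^2$. The left side of \eqref{eq:dd} takes values in $\{0,\pm1,\pm2\}$ on $Z$. Therefore
\[
|G(y)|\,d_1^2,\quad |G(y)|\,d_1d_3,\quad |G(y)|\,d_2^2\ \in\ \{1,2\}.
\]
By Ptolemy's theorem, $d_2^2=d_1^2+d_1d_3$. So the first two numbers both equal $1$, and $d_1=d_3$. This is false, since $\pi/N<3\pi/N<\pi-\pi/N$ for $N\ge5$.

Hence $G(y)=0$ for all such $y$, and $G=0$ by Lemma~\ref{lem:arc}.
\end{proof}

For $i\in[N]$ and $\eta\in\mu_N$, call $C_{i,\eta}=\{x\in Z:x_i=\eta\}$ a \emph{cell}. When $Z$ is identified with $\mathfrak S_N$, the additive functions are the functions of degree at most one in the sense of \cite{EFP11}. We use only the degree one case of their classification.

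\begin{theorem}[{\cite[Corollary~2]{EFP11}}]\label{thm:EFP}
An additive function $Z\to\{0,1\}$ is the indicator function of a disjoint union of cells.
\end{theorem}

\begin{corollary}\label{cor:two}
Let $\varphi$ be normalized, with all $g_a$ additive. Then one of the following holds in $R[u]$.
\begin{enumerate}
\item[(i)] $Q_a(u)=\prod_{i\in J_a}(u-\eta^{-1}x_i)$, for some $\eta\in\mu_N$ and a partition $[N]=\bigsqcup_aJ_a$.
\item[(ii)] $Q_a(u)=\prod_{\eta\in Y_a}(u-\eta^{-1}x_i)$, for some $i\in[N]$ and a partition $\mu_N=\bigsqcup_aY_a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $\sum_ag_a=1$, Theorem~\ref{thm:EFP} gives a partition of $Z$ into cells such that the support of each $g_a$ is a union of some of them. The cells $C_{i,\eta}$ and $C_{i',\eta'}$ meet whenever $i\ne i'$ and $\eta\ne\eta'$. So the labels of our cells pairwise share a coordinate, and hence they all share the same coordinate.

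If they share $\eta$, the support of $g_a$ is $\bigcup_{i\in J_a}C_{i,\eta}$, and \eqref{eq:g} gives $T_a(x)=\{\eta^{-1}x_i:i\in J_a\}$. If they share $i$, the support is $\bigcup_{\eta\in Y_a}C_{i,\eta}$, and $T_a(x)=\{\eta^{-1}x_i:\eta\in Y_a\}$. This proves (i) or (ii) on $Z$, and so in $R[u]$ by Lemma~\ref{lem:fiber}.
\end{proof}

\subsection{The case $N=4$}
Here $R_2$ has dimension five, and by \eqref{eq:omit} it is spanned by the six monomials $x_ix_j$ with $i<j$. So $e_2=0$ is the only linear relation among them.

\begin{proposition}\label{prop:four}
Let $N=4$ and let $\varphi$ be normalized. If some $g_a$ is not additive, then $\bm=(2,2)$ and $\{Q_1,Q_2\}=\{u^2-D,\,u^2+D\}$, where
\[
D=\alpha\,(x_ix_j+\sqrt{-1}\,x_kx_l),\qquad \{i,j,k,l\}=[4],\quad \alpha\in\C^\times .
\]
\end{proposition}

\begin{proof}
Write $g=g_a$, $T=T_a$ and $F_j=F_{a,j}$. By Corollary~\ref{cor:multi} and Lemma~\ref{lem:additive}, after renumbering the variables the constant $\gamma=\partial_{12}\partial_{34}g$ is nonzero. For $x\in Z$ let $\sgn(x)$ be the sign of $x$ as a rearrangement of $(1,\zeta,\zeta^2,\zeta^3)$. An alternating polynomial of degree two in four variables is zero, so
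\begin{equation}\label{eq:sign}
\sum_{x\in Z}\sgn(x)F(x)=0\qquad\text{for all }F\in R_2 .
\end{equation}

\textbf{Step 1.} \emph{We have $\bm=(2,2)$ and $F_1=0$.}
Let $Z'\subset Z$ consist of the eight points with $x_2=-x_1$, and hence $x_4=-x_3$. The double difference $\Delta=\gamma(x_1-x_2)(x_3-x_4)$ in \eqref{eq:dd} has modulus $4|\gamma|$ on $Z'$ and $2|\gamma|$ elsewhere on $Z$. Both numbers lie in $\{1,2\}$, so $\Delta=\pm2$ on $Z'$. Now $\Delta(x)=2$ forces $g(x)=1$, and $\Delta(x)=-2$ forces $g(x)=0$. Hence
\[
g=\tfrac12+\tfrac14\Delta=\tfrac12+\gamma x_1x_3\quad\text{on }Z'.
\]
Replace $x$ by $\omega x$ with $\omega\in\mu_4$, and compare the coefficients of the powers of $\omega$ with \eqref{eq:g}. We find $m_a=2$, and $F_1=0$, $F_2=4\gamma x_1x_3$ on $Z'$. In particular $g_{a'}$ is additive whenever $m_{a'}=1$. Since $\sum_{a'}g_{a'}=1$, this forces $\bm=(2,2)$.

The linear form $F_1$ vanishes on $Z'$, so $F_1=c(x_1+x_2)$ in $R$ for some $c$. Suppose that $c\ne0$. For $x\notin Z'$ the two elements of $T(x)$ then have nonzero sum, so they are adjacent and $F_2(x)=0$. On $Z'$ the function $\sgn(x)x_1x_3$ is constant, because it is invariant under $\sigma_{12}$, $\sigma_{34}$ and $\sigma_{13}\sigma_{24}$. This contradicts \eqref{eq:sign} for $F=F_2$. So $F_1=0$.

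\textbf{Step 2.} \emph{Determination of $D$.}
By Step 1, $Q_a=u^2-D$ with $D\in R_2$ and $D^2=1$ on $Z$. The other factor is $u^2+D$, and $g=(1+D)/2$. Multiplying $x$ by $\sqrt{-1}$ changes the signs of both $D(x)$ and $\sgn(x)$. Thus $\sgn\cdot D$ is a $\pm1$-valued function on the six $\mu_4$-orbits in $Z$, and its sum is zero by \eqref{eq:sign}. So there are at most $\binom63=20$ elements $D\in R_2$ with $D^2=1$ on $Z$.

Eight of them are the $\pm x_i^2$. On $Z$ we have $x_1x_2x_3x_4=-1$ and $(x_ix_j)^2=(x_kx_l)^2$, so twelve more are given by
\[
\alpha(x_ix_j+\sqrt{-1}\,x_kx_l),\qquad -2\sqrt{-1}\,\alpha^2=1,
\]
with six choices of $\{i,j\}$ and two of $\alpha$. These twenty elements are distinct, by \eqref{eq:omit} and the description of $R_2$ above. The first eight make $g$ additive, so $D$ is one of the last twelve.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:hom}}
The three formulas define nontrivial homomorphisms. For (I) this is the Whitney formula. For (II) it follows from $x_i^N=0$ and $x_i^j\ne0$ for $j<N$. For (III) it follows from the relations $c_2(V)c_2(V^\perp)=0$ and $c_2(V)^2=c_2(V^\perp)^2$ of $\Gr(2,\C^4)$.

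Conversely, let $\varphi$ be nontrivial, and regard it as a map to $R_K$. It is defined over a finitely generated subfield $K_0\subset K$, which we embed in $\C$. Proposition~\ref{prop:normal} gives $|\bm|=N$. Apply Corollary~\ref{cor:multi}, Proposition~\ref{prop:boolean}, Corollary~\ref{cor:two} and Proposition~\ref{prop:four} to the normalization of $\varphi$, and then undo the normalization. Over $\C$ we are left with three cases.

\textbf{Case I.} $\varphi(c(U_a))=\prod_{i\in J_a}(1+tx_i)$, with $t\ne0$ and $[N]=\bigsqcup_a J_a$.
The element $\sum_{i\in J_1}x_i$ is nonzero and defined over $\Q$, so $t\in K_0$. Each $\sum_{i\in J_a}x_i$ is $\mathfrak S_\bn$-invariant, and $e_1=0$ is the only relation in degree one. So each $J_a$ is a union of blocks, and $\varphi$ is of type (I).

\textbf{Case II.} $\varphi(c_j(U_a))=\gamma_{a,j}x_i^j$, with $\prod_a\sum_j\gamma_{a,j}z^j=1-\lambda z^N$ and $\lambda\ne0$.
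The $\gamma_{a,j}$ lie in $K_0$, because $x_i^j\ne0$ for $j<N$. As $\gamma_{1,m_1}\ne0$, the element $x_i^{m_1}$ is $\mathfrak S_\bn$-invariant. For $i'\ne i$ it differs from $x_{i'}^{m_1}$, as one sees at a point of $Z$ with $x_i=1$ and $x_{i'}=\zeta$. So $\{i\}$ is a block, and $\varphi$ is of type (II).

\textbf{Case III.} $\bm=(2,2)$, $\varphi(c_1(U_a))=0$ and $\varphi(c_2(U_1))=\alpha x_ix_j+\beta x_kx_l$, with $\beta=\pm\sqrt{-1}\,\alpha\ne0$.
The two monomials are linearly independent, so $\alpha,\beta\in K_0$. By the description of $R_2$, a permutation fixing this element preserves $\{i,j\}$ and $\{k,l\}$. Both sets are thus unions of blocks, and $\varphi$ is of type (III).\hfill$\Box$

\subsection*{Proof of Corollary~\ref{cor:ring}}
Take $\bm=\bn$. In type (I) the map $\pi$ is surjective, so it is a permutation that preserves ranks. Type (II) is projective. Type (III) occurs exactly when $\bn=(2,2)$ and $-1\in K^2$; it is of neither kind, and it is not surjective. If a projective endomorphism is surjective, then $A_K(\bn)$ is generated by one element of degree one, and every graded endomorphism is an Adams map. Finally, type (I) does not annihilate $c_1$, and a Grassmannian admitting type (II) is a projective space, whose cohomology is generated by $c_1$.\hfill$\Box$

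\section{Fixed Point Property}\label{sec:FPP}

\subsection{Flag manifolds of type $A$}
The condition in Conjecture~\ref{conj:FPP} is necessary by \cite{GH82}. We assume that it holds, and prove that the Lefschetz number $L(f)$ of every self-map $f$ is nonzero. All the rational cohomology rings below lie in even degrees, so $L(f)=\tr f^*$.

\begin{lemma}\label{lem:trace}
Let $\varphi$ be an Adams map or a projective endomorphism of $A_\Q(\bn)$ with $\tr\varphi=0$. Then at least two of the $n_b$ are odd, and for some $b$
\begin{equation}\label{eq:minus}
\varphi(c_1(V_b))=-c_1(V_b),\qquad \varphi(c_2(V_b))=c_2(V_b).
\end{equation}
\end{lemma}

\begin{proof}
The trace of the Adams map with parameter $t$ is the value of the Poincar\'e polynomial
\[
\prod_{j=1}^N(1-t^j)\Big/\prod_{b=1}^r\prod_{j=1}^{n_b}(1-t^j).
\]
The zeros of this polynomial are roots of unity other than $1$, and its order at $-1$ is $\lfloor N/2\rfloor-\sum_b\lfloor n_b/2\rfloor$. So $t=-1$, and at least two of the $n_b$ are odd.

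In the projective case the image lies in $\Q[x]/(x^N)$, where $x=c_1(V_b)$ and $n_b=1$. If $\varphi(x)=tx$, the trace is $1+t+\dots+t^{N-1}$. So $t=-1$ and $N$ is even, which gives a second odd part. Also $c_2(V_b)=0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:FPP} for complex flag manifolds}
The $n_b$ are distinct, so $f^*$ is an Adams map or projective by Corollary~\ref{cor:ring}. At most one $n_b$ is odd, so $L(f)\ne0$ by Lemma~\ref{lem:trace}.\hfill$\Box$

\medskip
We recall the cohomology in the other two cases; see \cite{Bor53}, and \cite{He16} for $\F=\R$. For $X=\Fl_{\mathbb H}(\bn)$ put $\bk=\bn$. For $X=\Fl_\R(\bn)$ with at most one odd part, put $k_b=\lfloor n_b/2\rfloor$ and discard a zero entry if there is one. If only one entry remains, $X$ is rationally acyclic and $L(f)=1$. Otherwise
\[
H^*(X;\mathbb Z[\tfrac12])\cong A_{\mathbb Z[1/2]}(\bk).
\]
This ring is torsion-free, its degree $j$ part is $H^{4j}$, and $c_j(V_b)$ corresponds to the real or symplectic Pontryagin class $p_j(V_b)$. The following argument is classical for $\mathbb HP^n$, and it is used for Grassmannians in \cite{Lin26}.

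\begin{lemma}\label{lem:steenrod}
If $|\bk|\ge3$ and $f^*$ is an Adams map or projective, then $L(f)\ne0$.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{lem:trace} gives a bundle $V_b$ whose classes satisfy $f^*p_1=-p_1$ and $f^*p_2=p_2$. These identities hold over $\mathbb Z[\frac12]$, and hence modulo $3$. By the splitting principle, $p_1$ is a sum of squares of classes of degree two, so the first mod $3$ Steenrod power is
\[
\mathcal P^1p_1=2(p_1^2-2p_2).
\]
This class is fixed by $f^*$, whereas naturality gives $f^*\mathcal P^1p_1=-\mathcal P^1p_1$. So $p_1^2-2p_2=0$ modulo $3$.

But $p_1^2-2p_2$ corresponds to the difference $s_{(2)}-s_{(1,1)}$ of Schubert classes of $\Gr(k_b,\C^{|\bk|})$. As $|\bk|\ge3$, at least one of the two is a member of the Schubert basis. The mod $3$ cohomology of this Grassmannian injects into that of $\Fl_\C(\bk)$, so we have a contradiction.
\end{proof}

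\subsection*{Proof of Theorem~\ref{thm:FPP} for quaternionic flag manifolds}
The $n_b$ are distinct, so $N\ge3$. Apply Corollary~\ref{cor:ring} and Lemma~\ref{lem:steenrod}.\hfill$\Box$

\subsection*{Proof of Theorem~\ref{thm:FPP} for real flag manifolds}
If the $k_b$ are distinct, the quaternionic proof applies. Otherwise we may assume that $n_1=2k$ and $n_2=2k+1$. The other parts are then even, and $k_1=k_2=k$ is the only coincidence in $\bk$. We must deal with endomorphisms that exchange the first two blocks. As Lin does for Grassmannians, we use Euler classes. Write $A=H^*(X;\Q)$, and call an element \emph{decomposable} if it lies in $(A_{>0})^2$.

\smallskip\noindent\textbf{Claim.} \emph{The class $f^*p_k(V_1)$ is either decomposable or equal to $c^2p_k(V_1)$ for some $c\in\Q$.}
\smallskip

The oriented flag manifold $\widetilde X=\operatorname{SO}(N)/\prod_b\operatorname{SO}(n_b)$ is the universal cover of $X$. Its rational cohomology is generated over $A$ by the Euler classes $\epsilon_b$ of the $V_b$ with $b\ne2$, and $\epsilon_b^2=p_{k_b}(V_b)$ \cite{Bor53,He16}. Thus it is the sum of the subspaces $A\epsilon_J$, where $\epsilon_J=\prod_{b\in J}\epsilon_b$ and $2\notin J$. The deck transformations reverse the orientations of any even number of the $V_b$. So they change the signs of the $\epsilon_b$ independently, and they act on the subspaces $A\epsilon_J$ through distinct characters.

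The pullback of $f^*V_1$ to $\widetilde X$ is orientable, and each deck transformation fixes its Euler class $\epsilon$ up to sign. Hence $\epsilon=c\,\epsilon_J$ for some $J$ and some homogeneous $c\in A$, and
\[
f^*p_k(V_1)=\epsilon^2=c^2\prod_{b\in J}p_{k_b}(V_b).
\]
This is decomposable unless $c$ is a scalar and $J=\{b\}$. In that case $n_b=2k$, so $b=1$. The claim follows.

If $|\bk|=2$, then $A=\Q[p]/(p^2)$ with $p=p_1(V_1)$. The claim gives $f^*p=c^2p$, so $L(f)=1+c^2>0$.

Let $|\bk|\ge3$. By Corollary~\ref{cor:ring} and Lemma~\ref{lem:steenrod}, it remains to exclude $f^*p_k(V_1)=t^kp_k(V_2)$ with $t\ne0$. In degree $k$, the space $A_{>0}/(A_{>0})^2$ is spanned by the $p_k(V_b)$ with $k_b\ge k$, and the only relation is that their sum is zero. There are at least two such classes, so $p_k(V_2)$ is not decomposable. It is not proportional to $p_k(V_1)$ either. Indeed, the two classes correspond to $x_{I_2}$ and $x_{I_1}$, which we evaluate on the set $Z$ for $|\bk|$ variables. Exchanging a coordinate in $I_1$ equal to $\zeta$ with a coordinate in $I_2$ equal to $1$ multiplies $x_{I_2}/x_{I_1}$ by $\zeta^2\ne1$. This contradicts the claim.\hfill$\Box$

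\subsection{Products}
The deformation of Section~\ref{sec:pre} also controls maps between the factors of a product. In this subsection algebras are commutative, connected and graded by cohomological degree.

\begin{definition}
A $\C$-algebra $A$ has \emph{level} $h$ if $A=B/(q)$ with $q\in B_h$, where $B$ is a reduced algebra that is finite and free over $\C[q]$ and has a presentation with all generators and relations in degrees less than $h$. A closed connected manifold is \emph{admissible} if it is rationally acyclic, or if its complex cohomology lies in even degrees and has a level.
\end{definition}

\begin{lemma}\label{lem:admissible}
The following manifolds are admissible.
\begin{enumerate}
\item Those whose cohomology is $A_\C(\bn)$, with the $x_i$ placed in an even degree $d$.
\item The spaces $G/H$, where $G$ is a compact connected simple Lie group and $H$ is a proper closed connected subgroup of maximal rank.
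\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take the $\mathfrak S_\bn$-invariants in the ring $B$ of Section~\ref{sec:pre}, namely $\C[x]^{\mathfrak S_\bn}/(e_1,\dots,e_{N-1})$. By Lemma~\ref{lem:fiber} this ring is reduced. It is free over $\C[q]$, being a graded direct summand of $B$. The level is $dN$.

(2) Let $S$ be the ring of polynomials on the complex Cartan subalgebra, and let $f_1,\dots,f_\ell$ be basic invariants of the Weyl group $W$ of $G$. Then $H^*(G/H;\C)=S^{W_H}/(f_1,\dots,f_\ell)$ by \cite{Bor53}. We use standard facts from \cite[\S\S\,3.16--3.20]{Hum90}. The largest degree, say that of $f_\ell$, is the Coxeter number $h_G$, and it occurs only once. A Coxeter element has a regular eigenvector $v$ whose eigenvalue has order $h_G$. So $f_1,\dots,f_{\ell-1}$ vanish on the orbit $Wv$, which has $|W|$ points, and $f_\ell$ is a nonzero constant there.

The proof of Lemma~\ref{lem:fiber}, with $Wv$ in place of $Z$, shows that $S/(f_1,\dots,f_{\ell-1})$ is reduced and free over $\C[f_\ell]$. The same then holds for $B=S^{W_H}/(f_1,\dots,f_{\ell-1})$.

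It remains to see that the polynomial ring $S^{W_H}$ is generated in polynomial degrees less than $h_G$. Give $H$ the positive roots inherited from $G$, and let $h'$ be the Coxeter number of a component of its root system. The highest root of this component is a sum of $h'-1$ positive roots of $G$. If $h'\ge h_G$, it must be the highest root of $G$, which has height $h_G-1$, and all the summands must be simple. Then $H$ contains every simple root of $G$, which is impossible. So $h'<h_G$, and the level is $2h_G$.
\end{proof}

\begin{lemma}\label{lem:one}
Let $A$ have level $h$, and let $A_1,\dots,A_k$ have levels $h_i\ge h$. The image of any nontrivial graded homomorphism $\varphi:A\to A_1\otimes\dots\otimes A_k$ lies in a single factor $A_i$, and $h_i=h$.
\end{lemma}

\begin{proof}
Write $A=B/(q)$ and $A_i=B^{(i)}/(q_i)$ as in the definition, and put $D=\bigotimes_iB^{(i)}$. The map $D\to\bigotimes_iA_i$ is bijective in degrees below $h$. Hence $\varphi$ lifts to a graded homomorphism $\Phi:B\to D$, and
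\[
\Phi(q)=\sum_{h_i=h}\lambda_iq_i,\qquad\lambda_i\in\C .
\]

Each of the finitely many points $p$ of the fiber $q=1$ defines a homomorphism $\rho_p:B\to\C[t]$, which sends a homogeneous $y$ to $y(p)t^{\deg y}$. These maps are jointly injective. Indeed, if they all kill a homogeneous $y$, then by scaling $y$ vanishes at every point where $q\ne0$. So $qy=0$ by reducedness, and $y=0$ by freeness. It follows that
\begin{equation}\label{eq:lines}
\prod_p\big(y^h-y(p)^hq^{e}\big)=0\qquad\text{for all }y\in B_e .
\end{equation}
The same construction applies to each $B^{(i)}$. Taking tensor products gives a jointly injective family of maps $\rho:D\to\C[t_1,\dots,t_k]$ with $\rho(q_i)=t_i^{h_i}$.

Let $y$ be a generator of $B$, of degree $e$ with $0<e<h$. The target of $\rho$ is a domain, so \eqref{eq:lines} gives a constant $c$ with
\[
\rho\Phi(y)^h=c\,w^e,\qquad w=\sum_{h_i=h}\lambda_it_i^h .
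\]
If all $\lambda_i$ vanish, then $\rho\Phi(y)=0$. If at least two are nonzero, then $w$ is nonconstant and squarefree, since two of its partial derivatives are coprime. As $h\nmid e$, we again get $\rho\Phi(y)=0$. In both cases $\varphi$ would be trivial.

So exactly one $\lambda_i$ is nonzero, and $\rho\Phi(y)\in\C\,t_i^e$ for every $\rho$. Write $D=B^{(i)}\oplus D'$, where $D'$ is the ideal generated by the positive-degree elements of the other factors. Each $\rho$ maps $B^{(i)}$ into $\C[t_i]$ and $D'$ into the ideal of the other variables. So every $\rho$ kills the $D'$-component of $\Phi(y)$, and $\Phi(y)\in B^{(i)}$.
\end{proof}

\begin{proposition}\label{prop:product}
Let $X_1,\dots,X_k$ be admissible. If every self-map of every $X_i$ has nonzero Lefschetz number, the same is true for $X=X_1\times\dots\times X_k$.
\end{proposition}

\begin{proof}
We use induction on $k$. Choose base points. For a self-map $f$ of $X$ and a subproduct $Y$, let $f_Y$ be the composite $Y\hookrightarrow X\xrightarrow{f}X\to Y$. If a factor is rationally acyclic, then $L(f)=L(f_Y)$ for the product $Y$ of the others. So assume that each $A_i=H^*(X_i;\C)$ has a level.

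Let $E$ be the set of indices of minimal level. By Lemma~\ref{lem:one} there is a map $\kappa:E\to E$ with $f^*A_i\subset A_{\kappa(i)}$; if $f^*$ is trivial on $A_i$, we take $\kappa(i)=i$. Choose a cycle of $\kappa$, of length $l$, and an index $i$ on it. Let $A'$ be the tensor product of the algebras in this cycle, and let $Y$ be the product of the remaining manifolds, possibly a point.

Since $f^*A'\subset A'$, the map $f^*$ preserves the ideals $A'_{\ge d}\otimes H^*(Y;\C)$. On their successive quotients it acts as $f^*|_{A'}\otimes f_Y^*$. Hence $L(f)=\tr(f^*|_{A'})\,L(f_Y)$. The map $f^*|_{A'}$ is a tensor product of linear maps followed by a cyclic permutation of the factors. Its trace is therefore the trace of their composite, which is $(f^l)^*|_{A_i}$. We obtain
\[
L(f)=L\big((f^l)_{X_i}\big)\,L(f_Y).
\]
The first factor is nonzero by hypothesis, and the second by induction.
\end{proof}

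We shall also use Wecken's theorem \cite{Wec42}: a self-map of a simply connected closed smooth manifold of dimension at least three is homotopic to a map without fixed points if its Lefschetz number is zero. On such a manifold, the FPP implies that all Lefschetz numbers are nonzero.

\subsection*{Proof of Theorem~\ref{thm:all}}
The flag manifolds of $\mathfrak{sl}(N,\F)$ are the $\Fl_\F(\bn)$. For the remaining real simple Lie algebras, Lin proves that the positive-dimensional flag manifolds with the FPP are exactly the three spaces in (3) \cite[Theorems~2 and~3, Appendix~B]{Lin26}. Every factor of a product is a retract of it, and so inherits the FPP. With Theorem~\ref{thm:FPP}, this proves that the condition is necessary.

For sufficiency we check the hypotheses of Proposition~\ref{prop:product}. The spaces in (1) and (2) satisfy them by Theorem~\ref{thm:FPP} and Lemma~\ref{lem:admissible}(1). Both $\mathbb OP^2$ and the quotient of $\Gr(2,\mathbb H^4)$ have cohomology $\C[u]/(u^3)\cong A_\C(1,2)$ with $\deg u=8$ \cite[\S\,5]{Lin26}. They are therefore admissible, and their Lefschetz numbers have the form $1+t+t^2>0$ with $t\in\Q$. Finally, $E_6/P_1$ is admissible by Lemma~\ref{lem:admissible}(2). It is simply connected and has the FPP, so its Lefschetz numbers are nonzero by Wecken's theorem. Proposition~\ref{prop:product} and the Lefschetz fixed point theorem finish the proof.\hfill$\Box$

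\subsection*{Proof of Corollary~\ref{cor:homog}}
Let $G/H$ be simply connected with the FPP. We may take $G$ connected, and then $H$ is connected. Translation by a topological generator of a maximal torus has a fixed point, so $H$ has maximal rank. By \cite{BdS49}, $G/H$ is a product of simply connected spaces of the kind in Lemma~\ref{lem:admissible}(2). Each of them has the FPP, so it is not $S^2$ and has dimension at least three. By Wecken's theorem its Lefschetz numbers are nonzero. Now apply Proposition~\ref{prop:product} to the factors of both given spaces.\hfill$\Box$

\end{document}
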